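\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\qed}{\hfill $\Box$}
\newcommand{\pf}{\noindent {\bf Proof.} }
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Almost perfect matchings in $t$-designs with blocks of size $2t$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Montgomery proved that every large Steiner triple system has a matching missing at most four vertices, and Kelly conjectured a constant bound for all Steiner systems. For blocks of size four, the best known bound has been larger than $\sqrt n$. We show that every $t$-design of order $n$ with blocks of size $2t$ has a matching missing only $O(\log n)$ vertices, which proves the conjectured bound for these parameters up to a logarithmic factor. The same holds for partite designs. In particular, any two orthogonal Latin squares of order $n$ have a common partial transversal with $n-O(\log n)$ cells.
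\end{abstract}

\section{Introduction}

A {\it $k$-graph} $H$ has a vertex set $V(H)$ and a collection of $k$-subsets of $V(H)$, called {\it edges}; repeated edges are allowed. A {\it matching} is a set of pairwise disjoint edges, and it is {\it perfect} if it covers $V(H)$. We write $H[U]$ for the subhypergraph induced on $U$, $H-U$ for $H[V(H)-U]$, and $[k]$ for $\{1,\ldots,k\}$.

Let $2\le t<k$ and $\lambda\ge 1$. A {\it $t$-$(n,k,\lambda)$ design} is a $k$-graph on $n\ge k$ vertices in which any $t$ vertices lie in exactly $\lambda$ edges. When $\lambda=1$ it is a {\it Steiner system} $S(t,k,n)$. A {\it partite $t$-$(n,k,\lambda)$ design}, or orthogonal array of strength $t$, has disjoint vertex classes $V_1,\ldots,V_k$ of size $n$; each edge has one vertex in each class, and any $t$ vertices from distinct classes lie in exactly $\lambda$ edges. For $t=2$ and $\lambda=1$, partite designs are Latin squares when $k=3$ and pairs of orthogonal Latin squares when $k=4$.

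Brouwer \cite{Bro} conjectured that every $S(2,3,n)$ has a matching missing at most four vertices. Alon, Kim and Spencer \cite{AKS} obtained the bound $O(n^{1/2}\log^{3/2}n)$, and Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY} reduced it to $O(\log n/\log\log n)$. Montgomery \cite{Mon23} then proved Brouwer's conjecture for large $n$, and showed that large Latin squares have partial transversals with $n-1$ cells.

Kelly (see \cite{GK}) conjectured that, for fixed $t$ and $k$, every $S(t,k,n)$ has a matching missing $O(1)$ vertices, and likewise in the partite setting. Much less is known for $k\ge 4$. For $S(2,4,n)$, the bound $O(n^{2/3})$ of \cite{AKS} was improved to $n^{2/3-1/96+o(1)}$ by Kang, K\"uhn, Methuku and Osthus \cite{KKMO}. For $S(t,2t,n)$ with $t\ge 3$, the nibble theorem of Gould and Kelly \cite{GK} gives $n^{t/(2t-1)+o(1)}$. We replace these powers of $n$ by a logarithm.

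\begin{theorem}\label{main}
For every integer $t\ge 2$ there is a constant $C$ with the following property. If $n\ge 2$ and $H$ is a $t$-$(n,2t,\lambda)$ design or a partite $t$-$(n,2t,\lambda)$ design, then $H$ has a matching covering all but at most $C\log n$ vertices.
\end{theorem}

Theorem~\ref{main} falls short of the conjectured $O(1)$ by the factor $\log n$, and this factor is the limit of our method. Indeed, the lines of the projective space $PG(d,3)$ form an $S(2,4,n)$ with $d=\Theta(\log n)$. Assign to the point spanned by $x$ the matrix $xx^T$ over $\mathbb{F}_3$. The four matrices on any line sum to zero. A signed sum of $r\le d+1$ independent points has a matrix of rank $r$, so adding and subtracting lines cannot turn it into a signed sum of fewer than $r$ points. Thus the bound $O(\log n)$ in our Lemma~\ref{shorten} is best possible.

Our starting point is the absorbing argument of Lu, Wang and Yu \cite{LWY} for $k$-partite $k$-graphs, which builds on \cite{RRS,Han}. There a leftover set is not made to disappear. Instead, a switch of a few edges exchanges it for a smaller leftover set, so divisibility obstacles need never be identified: they end up in the vertices that stay uncovered. Montgomery's addition structure \cite{Mon23} plays a similar role. When $k=2t$, the natural exchange returns as many vertices as it takes. We show that a chain of $O(\log n)$ exchanges does gain.

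Long chains, sparse representations of sums, and auxiliary graphs whose vertices are large collections of points were used by Kothari and Manohar \cite{KM} and by Alrabiah and Guruswami \cite{AG} to bound locally correctable codes. We need actual matchings rather than linear relations. To obtain them we adapt Janzer's count of degenerate cycles \cite{Jan} and use Montgomery's templates \cite{Mon19}. Finding a signed solution first and then realizing it with absorbers follows Keevash \cite{Kee} and Delcourt and Postle \cite{DP}.

In Section 2, we find a large matching avoiding any given small set, see Lemma~\ref{nibble}. In Section 3, we construct absorbers, and in Section 4, we carry out the exchanges. In Section 5, we combine the two to obtain a small set that absorbs all but $O(\log n)$ vertices of any small leftover, see Lemma~\ref{absorbing}. Theorem~\ref{main} follows at once from Lemmas~\ref{nibble} and~\ref{absorbing}.

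\section{Designs with a small set removed}

In this section, we set up notation and find a matching with a polynomially small leftover.

From now on $k=2t$, $H$ is as in Theorem~\ref{main}, and $V=V(H)$. By increasing $C$, we may assume that $n$ is sufficiently large in terms of $t$. Implicit constants depend only on $t$. If $H$ is not partite, we call it {\it ordinary} and put $V_1=\cdots=V_k=V$. A set is {\it balanced} if it meets all the $V_i$ in the same number of vertices. Let
$$\gamma=\frac1{8k^2},\qquad N=\frac{16(k^2+1)}{\gamma}+2,\qquad \delta=\frac{\gamma}{400N}.$$
Note that $N$ is an even integer.

We define a random tuple $X=(X_1,\ldots,X_k)\in V_1\times\cdots\times V_k$. If $H$ is partite, $X$ is a uniformly random edge. If $H$ is ordinary, choose a uniform element of $V^k$; keep it if it has a repeated entry, and otherwise replace it by a uniformly random edge in a uniformly random order. The replacement does not change the joint law of any $t$ entries. So in both cases {\it any $t$ entries of $X$ are independent and uniform on their classes}, and $X$ is an edge whenever its entries are distinct.

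For $v\in V_i$, let $X^v$ be $X$ conditioned on $X_i=v$. Its other $k-1$ entries form a {\it random petal} at $v$. Any $t-1$ of them are independent and uniform, and $X^v$ is an edge with probability at least $1-k^2/n$. In the ordinary case, the choice of $i$ affects only the order of the entries.

We need a result of Molloy and Reed \cite{MR}, in the form stated in \cite{EGJ}.

\begin{lemma}\label{MR}
Let $\Delta$ be sufficiently large in terms of $k$. Suppose a $k$-graph has maximum degree at most $\Delta$, and any two vertices lie in at most $\Delta^{1/4}$ edges. Then its edges can be partitioned into at most $\Delta+\Delta^{1-3/(4k)}\log^5\Delta$ matchings.
\end{lemma}

\begin{lemma}\label{nibble}
If $U\subseteq V$ is balanced and $|U|\le n^{1-\gamma}$, then $H-U$ has a matching covering all but at most $n^{1-1/(2k)}$ vertices of $V-U$.
\end{lemma}

\pf We first find a fractional perfect matching of $H-U$. Let $E$ be the event that $X$ is an edge of $H-U$. For $v\in V_i-U$, let $d(v)=\PP[E\mid X_i=v]$. Then $d(v)\ge 1-\theta$, where $\theta=(k^2+k|U|)/n=o(1)$.

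Let $\mathcal Z$ be the space of real functions on $V-U$ whose sum on each $V_i-U$ is zero, with the maximum norm. Extend these functions by zero on $U$, and write $f(X)=\sum_j f(X_j)$. For $f\in\mathcal Z$ and $v\in V_i-U$, let
$$Tf(v)=\EE[\mathbf 1_E\, f(X)\mid X_i=v].$$
By pairwise independence, $\EE[f(X)\mid X_i=v]=f(v)$; so $\|Tf-f\|_\infty\le k\theta\|f\|_\infty$. Let $\Pi$ subtract from a function its mean on each $V_i-U$. Then $\Pi T$ is within $2k\theta$ of the identity on $\mathcal Z$, so it has an inverse of norm at most $2$. Hence there is $f\in\mathcal Z$ with $\Pi(d+Tf)=0$ and $\|f\|_\infty\le 2\theta$.

Give each distinct edge $e$ of $H-U$ the weight $(1+\sum_{u\in e}f(u))\PP[X\text{ is an ordering of }e]$, which is positive. The total weight at $v$ is $(d(v)+Tf(v))/n$ in the partite case, and $k$ times this in the ordinary case. It is constant on each class, and the constants agree because $U$ is balanced. It is at least $1/(2n)$, while the total weight at any pair of vertices is at most $2k^2/n^2$. Rescaling, we obtain weights $\psi(e)$ with total $1$ at each vertex and at most $4k^2/n$ at each pair.

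Let $D=n/(4k^2)$, and keep each distinct edge $e$ independently with probability $D\psi(e)$. By Chernoff bounds, there is an outcome in which all degrees are within $n^{2/3}$ of $D$ and each pair lies in at most $\log^2 n$ edges. Apply Lemma~\ref{MR} with $\Delta=D+n^{2/3}$. The largest of the resulting matchings misses $O(n^{1-3/(4k)}\log^5 n)$ vertices. \qed

\section{Sets with many absorbers}

In this section, we find a large family of sets which can be absorbed in many ways. An {\it absorber} for $S\subseteq V$ is a set $B\subseteq V-S$ such that $|B|\le n^{\gamma/2}$ and both $H[B]$ and $H[B\cup S]$ have perfect matchings. We call $S$ {\it absorbable} if, for every $W\subseteq V-S$ with $|W|\le n^{1-\gamma}$, some absorber for $S$ is disjoint from $W$.

First, we prove a weighted form of Janzer's estimate \cite{Jan}. A {\it step system} on a finite set $\Omega$ of {\it states} is a finite set of {\it steps}, each with a tail and a head in $\Omega$ and a positive weight $w$, together with an involution, called {\it reversal}, that swaps tails and heads and preserves weights. The weight of a walk is the product of the weights of its steps.

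\begin{lemma}\label{walk}
Consider a step system on $\Omega$ of total weight at least $|\Omega|/2$, in which the steps leaving any one state have total weight at most $\Delta$. Let $\ell\ge\max\{2,\log|\Omega|\}$ be an integer. Suppose that, for each walk $P$ of length $\ell$, some steps leaving the end of $P$, of total weight at most $\eta$, are declared forbidden after $P$. If $200\ell^2\eta\Delta<1$, then there is a closed walk of length $2\ell$ such that, both in it and in its reversal, no step is forbidden after the $\ell$ steps cyclically preceding it.
\end{lemma}

\pf Let $G(x,y)$ be the total weight of the steps from $x$ to $y$. The matrix $G$ is symmetric, and $\tau_j:={\rm tr}\,G^{2j}=\sum_{x,y}G^j(x,y)^2$ is the total weight of the closed walks of length $2j$. Since $G$ has an eigenvalue at least $1/2$, we have $\tau_\ell\ge 4^{-\ell}$. By H\"older's inequality,
$$\tau_{\ell-1}\le |\Omega|^{1/\ell}\tau_\ell^{1-1/\ell}\le 4e\,\tau_\ell .$$

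Fix a position and a direction. A closed walk violating the condition there consists of a walk $P$ of length $\ell$ from $z$ to $x$, a step $\sigma$ from $x$ to $y$ that is forbidden after $P$, and a walk of length $\ell-1$ from $y$ to $z$. By the Cauchy--Schwarz inequality, the total weight of such walks is at most
$$\Big(\sum_{(P,\sigma)\text{ forbidden}}w(P)w(\sigma)G^{\ell}(z,x)\Big)^{1/2}\Big(\sum_{(P,\sigma)}w(P)w(\sigma)\frac{G^{\ell-1}(y,z)^2}{G^{\ell}(z,x)}\Big)^{1/2}.$$
The first sum is at most $\eta\tau_\ell$. In the second, summing over the walks $P$ from $z$ to $x$ cancels the denominator, so that sum is at most $\Delta\tau_{\ell-1}$. There are $4\ell$ choices of position and direction, and $4\ell(4e\eta\Delta)^{1/2}\tau_\ell<\tau_\ell$. \qed

\medskip

A {\it random flower} consists of a copy of $X$, called its {\it centre}, and a random petal at each entry of the centre; the petals are independent given the centre. The $k(k-1)$ entries of the petals form the {\it rim}. A flower is {\it proper} if its $k^2$ entries are distinct. In that case its centre is an edge, and each petal together with the corresponding vertex of the centre is an edge, which we call a {\it petal edge}. A flower is {\it sound} if it is proper and its rim is absorbable.

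A set of rim entries with at most $t-1$ entries in each petal is uniform and independent of the centre. A set of rim entries with at most $t$ entries in each petal, and exactly $t$ in at most $t$ petals, is also uniform. This is because any $t$ entries of the centre are independent, so the corresponding petals extend to independent copies of $X$.

In each petal, designate one of the $2t-1$ positions as its {\it tip}, $t-1$ positions as {\it upper}, and $t-1$ as {\it lower}. Let $\ba$ be the tuple of tips of the first $t$ petals, $\bb$ the tuple of the other tips, $\bc$ the tuple of all upper entries, and $\bd$ the tuple of all lower entries. These take values in product sets $\mathcal A,\mathcal B,\cC,\cD$. The previous paragraph gives the following facts.
\begin{itemize}
\item[(F1)] Each of the pairs $(\ba,\bb)$, $(\ba,\bc)$, $(\ba,\bd)$, $(\bb,\bc)$, $(\bb,\bd)$ is uniform on the corresponding product.
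\item[(F2)] Given any one of $\ba,\bb,\bc,\bd$, each entry of the flower outside that tuple is uniform on its class.
\end{itemize}

\begin{lemma}\label{flower}
A random flower is sound with probability at least $1-n^{-3\delta}$.
\end{lemma}

\pf Suppose not, and let $\mathcal N$ be the set of proper flowers that are not sound. The entries of a random flower are pairwise independent, so it is proper with probability $1-O(1/n)$. Hence $\mathcal N$ has probability $\beta\ge n^{-3\delta}/2$. For $F\in\mathcal N$, fix a set $W_F$ of at most $n^{1-\gamma}$ vertices, disjoint from the rim of $F$, which meets every absorber for that rim. For other flowers put $W_F=\emptyset$.

We will glue members of $\mathcal N$ along their rims so that all but one of them form an absorber for the rim of the remaining one, $F^*$, which misses $W_{F^*}$. We first glue along the tips, and then along the upper and lower entries.

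A {\it random row} $(F_1,\ldots,F_N)$ is generated as follows, with indices modulo $N$. Choose independent uniform $a_p\in\mathcal A$ for even $p$ and $a_p\in\mathcal B$ for odd $p$. Then, independently for each $p$, let $F_p$ be a random flower conditioned on its tip tuples being $a_{p-1}$ and $a_p$. A tip shared by consecutive flowers is counted as one entry of the row. The {\it top} of the row is $(\bc(F_p))_{p\in[N]}$, and its {\it bottom} is $(\bd(F_p))_{p\in[N]}$. For $J\subseteq[N]$, write $\bc_J=(\bc(F_p))_{p\in J}$.

\medskip

\textit{Claim 1. } If $J\ne[N]$, then $\bc_J$ is uniform. If $|J|\le N-2$ and $\zeta$ is an entry of the row outside its top, then $(\bc_J,\zeta)$ is uniform. The same holds for the bottom.

Omit one flower $F_q$. Since $(\ba,\bb)$ is uniform, the others can be generated in the order $F_{q+1},F_{q+2},\ldots$, starting from a uniform $a_q$ and conditioning each $F_p$ only on $a_{p-1}$. By (F1) and induction, $a_{p-1}$ and the upper tuples generated before $F_p$ are jointly uniform. So $F_p$ is an unconditioned random flower, independent of those tuples. By (F1) again, each later upper tuple is uniform given all the flowers before it. The first assertion follows by taking $q\notin J$. For the second, let $\zeta$ belong to $F_p$, take $q\notin J\cup\{p\}$, and use (F2). $\blacksquare$

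\medskip

For a row $\rho=(F_1,\ldots,F_N)$, let $V(\rho)$ be its vertex set and $W(\rho)=W_{F_1}$. Call $\rho$ {\it admissible} if all its flowers are in $\mathcal N$, its entries are distinct, and no entry outside $F_1$ lies in $W(\rho)$. Let $\Lambda=n^{\gamma/100}$.

\medskip

\textit{Claim 2. } A random row is admissible with probability at least $1/\Lambda$.

Let $T$ be the $\mathcal A\times\mathcal B$ matrix with entries $\PP[F\in\mathcal N\mid \ba=a,\bb=b]/\sqrt{|\mathcal A||\mathcal B|}$. Testing against constant vectors shows that $T$ has a singular value at least $\beta$. So all flowers of the row lie in $\mathcal N$ with probability ${\rm tr}\,(TT^{\top})^{N/2}\ge\beta^N$. Two flowers of a row share at most one tip tuple. Thus, by (F1) and (F2), each entry outside $F_p$ is uniform given $F_p$. Hence the other two conditions fail with probability $O(n^{-\gamma})$. The claim follows, as $\beta^N\ge 2^{-N}n^{-3\gamma/400}$. $\blacksquare$

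\medskip

Let $\pi$ be the law of a random row conditioned on being admissible. By Claim 2, every event has $\pi$-probability at most $\Lambda$ times its original probability.

We now define a step system. Let $m=\lceil n^{\gamma/16}\rceil$, so that $m^{N-1}\ge n^{k^2+1}$. A state $x=(c,d)$ has {\it upper slots} and {\it lower slots}, each indexed by $[N]\times[m]$. Each upper slot holds an element of $\cC$, and each lower slot holds an element of $\cD$. Let $\Omega$ be the set of all states. For $i\in[m]^N$, let $c_i\in\cC^N$ be the contents of the upper slots $(p,i_p)$, $p\in[N]$; define $d_i$ similarly.

A step is a tuple $(x,i,j,\rho,\rho')$, where $x=(c,d)\in\Omega$, $i,j\in[m]^N$, and $\rho,\rho'$ are rows in the support of $\pi$ such that $\rho$ has top $c_i$ and $\rho'$ has bottom $d_j$. Its tail is $x$. Its head $y$ is obtained by replacing $c_i$ with the top of $\rho'$ and $d_j$ with the bottom of $\rho$. We say that the step {\it reads} the old contents of these slots and {\it writes} the new ones. Its reversal is $(y,i,j,\rho',\rho)$, and its weight is
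$$w=m^{-2N}|\cC|^N|\cD|^N\pi(\rho)\pi(\rho').$$
Then $w/|\Omega|$ is the law of the following {\it random step}: choose $i,j$ uniformly, choose $\rho,\rho'$ from $\pi$, and fill the unchosen slots uniformly, all independently. The {\it new entries} of a step are the entries of $\rho$ outside its top and the entries of $\rho'$ outside its bottom.

For $u\in V$, with $\zeta$ ranging over the $O(1)$ entry positions of a row outside its top, let
\begin{align*}
f(c)&=m^{-N}|\cC|^N\sum_i\pi(\text{top}=c_i),\\
h_\zeta(c,u)&=m^{-N}|\cC|^N\sum_i\pi(\text{top}=c_i,\ \zeta=u),\\
h(c,u)&=\sum_\zeta h_\zeta(c,u),\qquad \Phi(c)=|V|\sum_{u\in V}h(c,u)^2 .
\end{align*}
Define $f'(d),h'(d,u),\Phi'(d)$ in the same way using bottoms. By the Cauchy--Schwarz inequality, for $U\subseteq V$,
\begin{equation}\label{cs}
\sum_{u\in U}h(c,u)\le\big(|U|\Phi(c)/n\big)^{1/2}\qquad\text{and}\qquad f(c)\le\sum_{u\in V}h(c,u)\le\Phi(c)^{1/2}.
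\end{equation}
The steps leaving $(c,d)$ have total weight $f(c)f'(d)$. Those with a new entry in $U$ have total weight at most
\begin{equation}\label{hit}
f'(d)\sum_{u\in U}h(c,u)+f(c)\sum_{u\in U}h'(d,u).
\end{equation}

\textit{Claim 3. } For a uniform state $(c,d)$, both $\EE\,\Phi(c)$ and $\EE\,\Phi'(d)$ are $O(\Lambda)$.

Fix $\zeta$, and expand $\EE\sum_u h_\zeta(c,u)^2$ as an average over pairs $i,i'\in[m]^N$. A pair that agrees exactly on $J\subseteq[N]$ contributes
$$|\cC|^{|J|}\sum_{u\in V}\sum_{g\in\cC^J}\pi(\bc_J=g,\ \zeta=u)^2\le|\cC|^{|J|}\max_{g,u}\pi(\bc_J=g,\ \zeta=u).$$
By Claim 1, this is at most $\Lambda/n$ if $|J|\le N-2$, and it is always at most $\Lambda|\cC|\le\Lambda n^{k^2}$. The proportion of pairs with $|J|\ge N-1$ is at most $Nm^{-(N-1)}\le Nn^{-k^2-1}$. So the average is $O(\Lambda/n)$. This bounds $\EE\,\Phi$, and $\Phi'$ is treated in the same way. $\blacksquare$

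\medskip

Call a state {\it irregular} if $\Phi(c)>\Lambda^4$ or $\Phi'(d)>\Lambda^4$. Delete every step for which
\begin{itemize}
\item[(a)] the tail or the head is irregular; or
\item[(b)] $V(\rho)$ meets $V(\rho')\cup W(\rho')$, or $V(\rho')$ meets $W(\rho)$; or
\item[(c)] some vertex held in an unchosen slot lies in $W(\rho)\cup W(\rho')$.
\end{itemize}
The set of deleted steps is closed under reversal. Since $\EE f=\EE f'=1$, (\ref{cs}) and Claim 3 show that a random step has an irregular tail with probability at most
$$\EE[\Phi^{1/2}\mathbf 1_{\Phi>\Lambda^4}]+\EE[\Phi'^{1/2}\mathbf 1_{\Phi'>\Lambda^4}]\le(\EE\,\Phi+\EE\,\Phi')/\Lambda^2=o(1).$$
By reversal, the same holds for the head. Under $\pi$, each entry takes each value with probability at most $\Lambda/n$, so (b) has probability $O(\Lambda n^{-\gamma})$. Also, (c) has probability $O(mn^{-\gamma})$. Thus the remaining steps have total weight at least $|\Omega|/2$.

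Let $\ell=\lceil\log|\Omega|\rceil=O(m\log n)$. Declare a step forbidden after a walk $P$ of length $\ell$ if one of its new entries lies in $V(\rho)\cup W(\rho)$ for some row $\rho$ of a step of $P$. These sets contain at most $3\ell n^{1-\gamma}$ vertices in total. By (\ref{cs}) and (\ref{hit}), we may take $\Delta=\Lambda^4$ and $\eta=2\Lambda^4(3\ell n^{-\gamma})^{1/2}$ in Lemma~\ref{walk}. Then
$$\ell^2\eta\Delta=O(\ell^{5/2}\Lambda^8n^{-\gamma/2})=o(1).$$
Let $\sigma_0,\ldots,\sigma_{2\ell-1}$ be the closed walk given by that lemma.

Consider the $4\ell N$ flowers in its steps. In each step, give the $p$th flower of $\rho$ the sign $(-1)^p$, and the $p$th flower of $\rho'$ the opposite sign. Let $F^*$ be the first flower in the first row of $\sigma_0$; it is negative.

\medskip

\textit{Claim 4. } Each vertex of these flowers either occurs once, in a centre, or occurs exactly twice, in the rims of two flowers of opposite signs. No vertex outside $F^*$ lies in $W_{F^*}$.

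The new entries of the steps are distinct vertices. Within a step, this follows from admissibility and (b). For two different steps, it holds because one of them is among the $\ell$ steps preceding the other. All remaining entries belong to tuples that are read.

Each tuple written in a slot is read by the next step, in cyclic order, that chooses this slot. This pairs the written tuples with the read tuples. The two paired flowers have the same index $p$, and one lies in a first row and the other in a second row; so their signs are opposite. Each tip lies in two consecutive flowers of a row, which also have opposite signs. This proves the first assertion.

The vertices of $\sigma_0$ outside $F^*$ miss $W_{F^*}$, by admissibility and (b). For $r\ne0$, the tips and centre entries of $\sigma_r$ are new both in $\sigma_r$ and in its reversal, and $\sigma_0$ is among the $\ell$ preceding steps in one of the two directions. So they miss $W_{F^*}$ too.

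Finally, consider a tuple written by $\sigma_r$ and read by $\sigma_{r'}$, where $r,r'\ne0$. If it stays in its slot during $\sigma_0$, it misses $W_{F^*}$ by (c). Otherwise $0<r<r'<2\ell$. If $r\le\ell$, use the fact that its entries are new in $\sigma_r$. If $r>\ell$, then $r'>\ell$, and we use the fact that they are new in the reversal of $\sigma_{r'}$. $\blacksquare$

\medskip

Let $S$ be the rim of $F^*$, and let $B$ be the set of vertices of the flowers that are not in $F^*$. Then $|B|\le4\ell Nk^2\le n^{\gamma/2}$. By Claim 4, the petal edges of the positive flowers, together with the centres of the negative flowers other than $F^*$, form a perfect matching of $H[B\cup S]$. Likewise, the petal edges of the negative flowers other than $F^*$, together with the centres of the positive flowers, form a perfect matching of $H[B]$. So $B$ is an absorber for $S$ that misses $W_{F^*}$, a contradiction. \qed

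\section{Signed sums of edges}

In this section, we exchange a large leftover for a small one, allowing edges to overlap and to have negative coefficients.

An edge $e$ is {\it good} if a random flower with centre $e$ is sound with probability at least $1-n^{-\delta}$; this does not depend on the ordering of $e$. A vertex $v$ is {\it good} if $X^v$ is a good edge with probability at least $1-n^{-\delta}$. By Lemma~\ref{flower} and Markov's inequality, $X$ is a good edge with probability at least $1-n^{-2\delta}$, and each class has at most $n^{1-\delta}$ vertices that are not good. In particular, we can fix a good edge $b$ all of whose vertices are good.

We regard vertices as the basis vectors of $\mathbb Z^V$, and identify a set or tuple of vertices with their sum. For $x\in\mathbb Z^V$, let $|x|$ be its $\ell_1$-norm. Let $\|x\|$ be the least number of terms in an expression of $x$ as a sum of good edges with signs $\pm1$, repetitions allowed; put $\|x\|=\infty$ if there is no such expression. Clearly $\|x\pm y\|\le\|x\|+\|y\|$.

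Let $\Gamma$ be the group of integer vectors that are supported on good vertices and have sum zero on each class. Let $K=\lceil k\log_2n\rceil$ and $s=4k^2K$.

\begin{lemma}\label{shorten}
For every $x\in\Gamma$ with $|x|\le\log^4n$, there is $x'\in\Gamma$ with $|x'|\le s$ and $\|x-x'\|\le K|x|$.
\end{lemma}

\pf We treat the classes separately. So it suffices to obtain $|x'|\le4kK$ when $x=\sum_{l=1}^m(v_l-u_l)$, where $m=|x|/2\ge1$ and all $v_l,u_l$ are good vertices of $V_1$.

Let $I=\{3,\ldots,t+1\}$, $I'=\{t+2,\ldots,k\}$ and $\mathcal P=\prod_{i\in I\cup I'}V_i$. For $P\in\mathcal P$, let $\langle P\rangle=\sum_{i\in I}P_i-\sum_{i\in I'}P_i$. A {\it random link} is a pair $(Y,Y')$, where $Y$ is a copy of $X$, and $Y'$ is a further copy conditioned on $Y'_2=Y_2$. Its {\it ends} are $a=Y_1$ and $a'=Y'_1$, its {\it input} is $P=(Y_I,Y'_{I'})$, and its {\it output} is $Q=(Y'_I,Y_{I'})$. Then
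\begin{equation}\label{link}
Y-Y'=a-a'+\langle P\rangle-\langle Q\rangle .
\end{equation}
Outside position $2$, any $t$ entries of one of $Y,Y'$ and any $t-1$ entries of the other are jointly uniform. Hence each of the pairs $(a,a')$, $(a,P)$, $(a',P)$, $(a,Q)$, $(a',Q)$ is uniform.

Fix good vertices $v,u\in V_1$. Let $a_0=v$ and $a_K=u$, and choose $a_1,\ldots,a_{K-1}\in V_1$ independently and uniformly. Independently for $j\in[K]$, take a random link $(Y^j,Y'^j)$ conditioned on having ends $a_{j-1},a_j$. Let $P^j$ and $Q^j$ be its input and output. Each $Y^j$ and $Y'^j$ is distributed as $X$, $X^v$ or $X^u$.

Any $K-1$ of the inputs are jointly uniform. Indeed, after one link is omitted, the links before it can be generated one by one starting from $v$, and those after it can be generated independently starting from $u$. Each input is then uniform given the links generated earlier. It follows that the density $g$ of $(P^1,\ldots,P^K)$ relative to the uniform distribution is at most $|\mathcal P|=n^{k-2}$. The same statements hold for the outputs.

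Now form an array $Z\in\mathcal P^{[K]\times[2]}$. Choose $i\in[2]^K$ uniformly, put $P^j$ in position $(j,i_j)$, and fill the other positions independently and uniformly. Let $Z'$ be the same array with each $P^j$ replaced by $Q^j$. We call this whole random experiment a {\it move} for $(v,u)$. Writing $\langle Z\rangle$ for the sum of $\langle\cdot\rangle$ over the array, (\ref{link}) gives
\begin{equation}\label{move}
v-u+\langle Z\rangle-\langle Z'\rangle=\sum_{j=1}^K(Y^j-Y'^j).
\end{equation}

The density of $Z$ is $f(z)=2^{-K}\sum_ig(z_i)$, where $z_i=(z_{j,i_j})_{j\in[K]}$. For uniform $z$ and $i\ne i'$, we have $\EE[g(z_i)g(z_{i'})]=1$, since the tuples $z_i,z_{i'}$ share at most $K-1$ positions. Also $\EE[g(z_i)^2]\le n^{k-2}$. Therefore $\EE[(f-1)^2]\le2^{-K}n^{k-2}\le n^{-2}$. So $Z$ is within total variation distance $1/n$ of uniform, and so is $Z'$.

Take a move for each $(v_l,u_l)$, with arrays $Z_l,Z_l'$. We can couple these moves so that, with probability at least $1-2m/n$, we have $Z'_l=Z_{l+1}$ for all $l<m$. With probability $1-O(mKn^{-\delta})$, all $2mK$ tuples in the links are good edges and all vertices in $Z_1$ and $Z_m'$ are good. Fix an outcome with all these properties, and let $x'=\langle Z'_m\rangle-\langle Z_1\rangle$. Then $x'\in\Gamma$ and $|x'|\le4kK$. Summing (\ref{move}) gives $\|x-x'\|\le2mK$. \qed

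\medskip

A {\it short relation} is an integer vector $y$, supported on good vertices, with $|y|\le\log^2n$ and $\|y\|\le\log^3n$. A {\it signed subsum} of a multiset $\cF$ of vectors is a vector $\sum_{f\in\cF}\varepsilon_ff$ with all $\varepsilon_f\in\{0,\pm1\}$. Next, we show that one small multiset of edges accounts for all the short relations we shall use. The proof applies the standard argument on maximal dissociated sets twice.

\begin{lemma}\label{family}
For every set $R$ of good vertices, there is a multiset $\cF$ of $O(|R|\log^{10}n)$ good edges with the following property. If $L\subseteq R$ is a sum of at most $|R|$ short relations, then $L$ is a signed subsum of $\cF$.
\end{lemma}

\pf For each good vertex $v$, fix a vertex $b_v\in b$ in the same class, and let $\hat v=v-b_v\in\Gamma$. Let $m=\lfloor\log^3n\rfloor$. Call a set $D$ of good vertices {\it free} if $\|\sum_{u\in D}\varepsilon_u\hat u\|>4Km$ for all nonzero $\varepsilon\in\{0,\pm1\}^D$.

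No set $D$ of size $m$ is free. To see this, apply Lemma~\ref{shorten} to $\sum_{u\in Q}\hat u$ for each $Q\subseteq D$. There are at most $(2kn+1)^s<2^m$ possible vectors $x'$, so two subsets give the same one, and their difference shows that $D$ is not free.

Let $D$ be a maximal free set; so $|D|<m$. By maximality, for every good vertex $v$ there is an integer vector $\varphi(v)$, supported on $D\cup b$, such that
$$|\varphi(v)|\le2m+1\qquad\text{and}\qquad\|v-\varphi(v)\|\le4Km=O(\log^4n).$$
(For $v\in D$, take $\varphi(v)=v$.) Extend $\varphi$ linearly. For every short relation $y$, we have $|\varphi(y)|=O(\log^5n)$ and $\|\varphi(y)\|=O(\log^6n)$.

Among the vectors $\varphi(y)$ with $y$ a short relation, choose a maximal collection $g_1,\ldots,g_q$ whose $2^q$ subset sums are distinct. These sums are supported on $D\cup b$, so $2^q\le(q\log^6n)^{m+k}$, and hence $q\le\log^4n$. By maximality, each such $\varphi(y)$ is a signed subsum of $g_1,\ldots,g_q$.

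Let $\cF$ consist of the edges in a shortest expression of $v-\varphi(v)$ for each $v\in R$, together with $|R|$ copies of the edges in a shortest expression of each $g_i$. Then $|\cF|=O(|R|\log^{10}n)$. If $L\subseteq R$ is a sum of at most $|R|$ short relations, then $\varphi(L)$ is an integer combination of the $g_i$ with coefficients at most $|R|$ in absolute value. Thus $L=\sum_{v\in L}(v-\varphi(v))+\varphi(L)$ is a signed subsum of $\cF$. \qed

\section{From signed sums to matchings}

In this section, we use sound flowers to turn signed sums into matchings, and we complete the proof of Theorem~\ref{main}. We need a lemma of Montgomery \cite{Mon19}.

\begin{lemma}\label{template}
There is an integer $h_0\ge1$ such that, for every $h\ge h_0$, some bipartite graph of maximum degree at most $100$, with classes $P$ and $Q\cup Z$ where $|P|=3h$ and $|Q|=|Z|=2h$, has the following property. For every $Z'\subseteq Z$ with $|Z'|=h$, there is a perfect matching between $P$ and $Q\cup Z'$.
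\end{lemma}

\begin{lemma}\label{realize}
Let $R\subseteq V$, and let $\cF$ be a multiset of good edges, with $|R|,|\cF|\le n^{1-7\gamma/4}$. Then there is $A\subseteq V-R$ with $|A|\le n^{1-\gamma}/2$ such that $H[A\cup L]$ has a perfect matching whenever $L\subseteq R$ is a signed subsum of $\cF$.
\end{lemma}

\pf Replace each member of $\cF$ by $h_0$ copies. Let $d_v$ be the number of members containing $v$; so $d_v=0$ or $d_v\ge h_0$.

We build an auxiliary $k$-graph $\cK$ whose vertices are labelled by vertices of $H$, so that the labels on each edge form a good edge. For each $f\in\cF$, take two new disjoint edges labelled by $f$. Let $Z_v$ be the set of the $2d_v$ vertices with label $v$ created in this way. For each $v$ with $d_v>0$, do the following.
\begin{itemize}
\item Fix $e_v\in\cF$ containing $v$.
\item Take the graph of Lemma~\ref{template} with $h=d_v$ and classes $P_v$ and $Q_v\cup Z_v$, where $Q_v$ consists of new vertices of $\cK$ with label $v$.
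\item For each $p\in P_v$, add a set $S_p$ of $k-1$ new vertices labelled by $e_v-\{v\}$.
\item For each edge $py$ of the graph, add the edge $S_p\cup\{y\}$ to $\cK$.
\end{itemize}
Then $\cK$ has $O(|\cF|)$ vertices and edges, and all its degrees are between $1$ and $101$.

\medskip

\textit{Claim 1. } If a set $L$ is a signed subsum of $\cF$, then $\cK$ has a matching that misses exactly one vertex with label $v$ for each $v\in L$, and no other vertex.

Write $L=\sum_f\varepsilon_ff$, and use $1-\varepsilon_f$ of the two edges created for $f$. This leaves $d_v+\sum_{f\ni v}\varepsilon_f$ vertices of $Z_v$ uncovered, which is $d_v+1$ if $v\in L$ and $d_v$ otherwise. If $v\in L$, set one of them aside. By Lemma~\ref{template}, the remaining $d_v$ vertices, the set $Q_v$, and the sets $S_p$ with $p\in P_v$ can be covered exactly by disjoint edges. $\blacksquare$

\medskip

\textit{Claim 2. } For each vertex $y$ of $\cK$ we can choose a petal $T_y$ at the label of $y$ so that these petals are pairwise disjoint and miss $R$, and so that for every edge $g$ of $\cK$ the petals $T_y$, $y\in g$, form a sound flower with the labels of $g$ as centre.

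Choose the petals one at a time. For an edge $g$, let $q(g)$ be the probability that its flower is not sound when its unchosen petals are chosen independently at random. Initially $q(g)\le n^{-\delta}$.

Let $T_y$ be a random petal. By Markov's inequality, for each of the at most $101$ edges $g$ containing $y$, the value $q(g)$ grows by a factor of more than $400$ with probability at most $1/400$. Also, $T_y$ meets $R$ or an earlier petal with probability $o(1)$. So we can choose $T_y$ avoiding all these events. At the end, each $q(g)$ is $0$ or $1$ and is at most $400^kn^{-\delta}<1$. $\blacksquare$

\medskip

For each edge $g$ of $\cK$ in turn, choose an absorber $B_g$ for $\bigcup_{y\in g}T_y$ that misses $R$, all the petals, and all earlier absorbers. This is possible, since only $O(n^{1-5\gamma/4})$ vertices must be avoided. Let $A$ be the union of all the $T_y$ and all the $B_g$. Then $|A|=O(n^{1-5\gamma/4})$.

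Given $L$, take the matching of Claim 1. For each edge $g$ in it, use a perfect matching on $B_g\cup\bigcup_{y\in g}T_y$. For each other edge $g$, use a perfect matching on $B_g$. For each $v\in L$, use the edge $T_y\cup\{v\}$, where $y$ is the missed vertex with label $v$. Together these form a perfect matching of $H[A\cup L]$. \qed

\medskip

We can now prove the absorbing lemma.

\begin{lemma}\label{absorbing}
There is a balanced set $A^*\subseteq V$ with $|A^*|\le n^{1-\gamma}$ such that, for every balanced $U\subseteq V-A^*$ with $|U|\le n^{1-1/(2k)}$, the $k$-graph $H[A^*\cup U]$ has a matching covering all but $O(\log n)$ of its vertices.
\end{lemma}

\pf For $v\in V$, call a set $T$ of $k-1$ good vertices {\it useful for $v$} if $T\cup\{v\}$ is an edge, and is a good edge in case $v$ is good. A random petal at $v$ is useful with probability $1-o(1)$, and it meets any fixed set of at most $n/(2k)$ vertices with probability at most $1/2$. Choosing greedily, we find at least $n/(2k^2)$ disjoint useful sets for $v$.

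Let $p=n^{-2\gamma}$, and select each good vertex independently with probability $p$. By Chernoff bounds, there is an outcome in which at most $2pn$ vertices of each class are selected and, for every $v$, at least $p^kn=n^{1-1/(4k)}$ of its disjoint useful sets are selected. Add further good vertices to obtain a balanced set $R$ with $\lceil2pn\rceil$ vertices in each class.

Let $\cF$ be given by Lemma~\ref{family} for $R$, let $A$ be given by Lemma~\ref{realize}, and put $A^*=A\cup R$. Taking $L=\emptyset$ shows that $H[A]$ has a perfect matching. So $A^*$ is balanced, and $|A^*|\le n^{1-\gamma}$.

Given $U$, cover its vertices greedily by disjoint edges, each with $k-1$ vertices in $R$. The rest of $R$ is balanced. In the ordinary case, discard fewer than $k$ of its vertices to make its size divisible by $k$. Let $L$ be the resulting set. Then $|R-L|=O(n^{1-1/(2k)})$, so every vertex still has at least $n^{1-1/(4k)}/2$ disjoint useful sets inside $L$.

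Partition $L$ into balanced $k$-sets $Y_1,\ldots,Y_r$. Let $x_0=0$. For $j\in[r]$, let $x_j$ be the vector given by Lemma~\ref{shorten} for $x_{j-1}+Y_j-b\in\Gamma$, and let $y_j=x_{j-1}+Y_j-x_j$. Then
$$|y_j|\le2s+k\qquad\text{and}\qquad\|y_j\|\le K(s+2k)+1.$$
So each $y_j$ is a short relation, and $\sum_{j=1}^ry_j=L-x_r$.

Next we replace $x_r$ by a subset of $L$. Write $x_r$ as a sum of at most $s$ terms $\pm v$ with $v$ good. For each term $+v$, subtract a good edge formed by $v$ and a useful set; this replaces the term by $k-1$ negative terms. Then, for each negative term $-v$, add a good edge formed by $v$ and a useful set in $L$, choosing these useful sets pairwise disjoint. We obtain a set $Z\subseteq L$ with $|Z|\le k^2s$ and $\|x_r-Z\|\le ks$. So $x_r-Z$ is also a short relation.

Thus the set $L-Z$ is a sum of $r+1\le|R|$ short relations. By Lemma~\ref{family}, it is a signed subsum of $\cF$. By Lemma~\ref{realize}, $H[A\cup(L-Z)]$ has a perfect matching. Together with the edges covering $U$, this misses at most $k^2s+k=O(\log n)$ vertices of $A^*\cup U$. \qed

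\medskip

\noindent{\bf Proof of Theorem~\ref{main}.} Let $A^*$ be given by Lemma~\ref{absorbing}. By Lemma~\ref{nibble}, $H-A^*$ has a matching whose uncovered set $U$ has at most $n^{1-1/(2k)}$ vertices. The set $U$ is balanced, so Lemma~\ref{absorbing} extends this matching to one that misses $O(\log n)$ vertices of $H$. \qed

\end{document}
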